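\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CO}{\mathcal O}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\uG}{\underline{\mathcal G}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\BA}{\mathbb A}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\RM}{\mathrm M}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GSp}{\mathrm{GSp}}
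\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lie}{Lie}

\title[Regular models with multiplicities at most two]
{Regular models of Shimura varieties with multiplicities at most two at arbitrary parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yang, Zachos and Zhao resolved the symplectic and split even orthogonal local models of maximal parahoric level at an odd prime, with a normal crossings special fiber whose components have multiplicity at most two. We prove that the same bound can be achieved at every parahoric level. The result holds over the reflex field and for every minuscule cocharacter. It covers split classical groups and unramified unitary groups at all primes, and all orthogonal groups at odd primes. In the Siegel case the bound we obtain is optimal at each level. The proof uses weighted blow-ups along Schubert cells, with weights chosen so that the only stabilizer that occurs is $\mu_2$.
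\end{abstract}

\maketitle

\section{Introduction}

The canonical integral models of Shimura varieties with parahoric level are rarely regular. For intersection theory, and for the study of nearby cycles, one would like to replace them by regular models whose special fiber has normal crossings. The usefulness of such a model depends on the multiplicities in its special fiber. For instance, the model is logarithmically smooth when these are prime to $p$. This paper is about how small the multiplicities can be made.

The question can be posed on local models. Let $F$ be a $p$-adic field with ring of integers $\CO$ and uniformizer $\pi_0$. Let $(G,\CG,\{\mu\})$ be a local model triple over $F$, with $\CG$ parahoric and with reflex field $E$. Write $\RM=\RM^{\rm loc}_{\CG,\mu}$ for its canonical local model over $\CO_E$; see \cite{PZ,AGLR}. The following conjecture is due to Pappas \cite[\S 2.12]{P}, \cite[\S 8.4]{PRS}.

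\begin{conj}\label{conj}
Some $\CG_{\CO_E}$-equivariant proper modification of $\RM$, which leaves the generic fiber unchanged, is regular and has as special fiber a possibly non-reduced divisor with simple normal crossings.
\end{conj}

We call such a modification an \emph{equivariant resolution}. Yang, Zachos and Zhao \cite[Theorem 1.2]{YZZ} construct one for $\GSp_{2g}$ and split $\GSO_{2g}$, with the cocharacters of maximal isotropic Grassmannians, when $p>2$ and $\CG$ is maximal parahoric. They prove more than the conjecture asks: all multiplicities are one or two, whatever $g$ is. Our aim is to establish this stronger conclusion at all parahoric levels.

Suppose that $G$ is tamely ramified, and let $e$ be the degree of its splitting field over $\breve F$. Let $\ff$ be the facet of the building of $G_{\rm ad}$ over $F$ that defines $\CG$. Normalize affine roots by $\mathrm{val}(\pi_0)=1$. Our hypothesis is that, for some $N\in\{1,2\}$,
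\begin{equation*}\tag{$\dagger$}\label{hyp}
\begin{gathered}
e\mid N,\text{ and the closure of $\ff$ contains a point $x$ at which}\\
\text{all affine roots of $G_{\breve F}$ take values in $\tfrac1N\BZ$.}
\end{gathered}
\end{equation*}
In other words, $x$ becomes hyperspecial over $\breve F(\pi_0^{1/N})$.

\begin{thm}\label{thm:main}
Assume \eqref{hyp}, and put $h=N/e(E/F)\in\{1,2\}$. There is a $\CG_{\CO_E}$-stable closed subscheme of $\RM$, supported in the special fiber, whose blow-up $\RM^\reg$ is regular. The special fiber of $\RM^\reg$ has simple normal crossings, and each of its components has multiplicity at most $h$.
\end{thm}

Thus a uniformizer of $E$ is, at each point of the special fiber of $\RM^\reg$, a unit times
\[
x_1\cdots x_a\,(y_1\cdots y_b)^2,
\]
where the $x_i$ and $y_j$ form part of a regular system of parameters.

\begin{cor}\label{cor:classical}
For the following groups, $\RM$ has an equivariant resolution over $\CO_E$ with multiplicities at most two, for every parahoric $\CG$ and every minuscule $\mu$:
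\begin{enumerate}
\item split groups with simple factors of types $A$, $B$, $C$, $D$, for every $p$;
\item $\mathrm{GU}(V)$ for a hermitian space $V$ over the unramified quadratic extension of $F$, for every $p$;
\item $\mathrm{SO}(V)$, $\GSO(V)$ and $\mathrm{GSpin}(V)$ for any non-degenerate quadratic space $V$, for $p>2$;
\item products and unramified Weil restrictions of these groups.
\end{enumerate}
\end{cor}

The bound cannot be lowered. For $G=\GSp_{2g}$, the standard parahoric levels are indexed by the non-empty subsets $I\subset\{0,\dots,g\}$, and the vertices $0$ and $g$ are the hyperspecial ones.

\begin{prop}\label{prop:sharp}
Let $G=\GSp_{2g}$ and $\mu=(1^{(g)},0^{(g)})$. The least $m$ for which the local model of level $I$ has an equivariant resolution with multiplicities at most $m$ is $1$ if $I\cap\{0,g\}\neq\emptyset$, and is $2$ otherwise.
\end{prop}

\begin{remark}
(1) Corollary \ref{cor:classical} removes from the existence statement of \cite[Theorem 1.2]{YZZ} the restrictions on the level and on $p$, and keeps its bound. It also extends to all levels the results of Pappas--Zachos \cite{PaZa} on quadrics at vertex level. For ramified even orthogonal groups and maximal isotropic Grassmannians we have $h=1$, which extends \cite[\S 5]{YZZss} to all levels. Earlier resolutions at non-maximal level include those of Genestier \cite{Ge} for $\GSp_6$, of Faltings \cite{Fa1,Fa2} for the Siegel parahoric and for Grassmannians of planes, and of Gora \cite{Gora} for $\GL_5$. See \cite[Table 1]{YZZss} for a fuller list.

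(2) Several ideas are borrowed. Genestier \cite{Ge} proposed to start from the model of a larger parahoric and to blow up Schubert varieties there. Contracting slices in Schubert varieties go back to Kazhdan--Lusztig \cite{KL}, and the inductive blow-up of conical strata to MacPherson--Procesi \cite{MP}. Knutson \cite{Kn} uses a circle action to resolve Richardson varieties by orbifolds. We present weighted blow-ups as $\Gm$-quotients, following W{\l}odarczyk \cite{W}. What we add is a choice of weights that controls the stabilizers, and an invariant that bounds the multiplicities through the induction.

(3) Theorem \ref{thm:main} also applies to all but one of the standard levels of split $E_6$, and to all but seven for split $E_7$. It is natural to ask whether the bound $N/e(E/F)$ holds for every $N$. We do not prove this. For $N\geq3$ larger stabilizers appear, and our estimate fails for them. Wildly ramified groups and disconnected quasi-parahoric group schemes are not treated either.
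\end{remark}

Here is an outline of the proof. We spread the local model of the \emph{point} $x$ out to a family $Y$ over a line with coordinate $t$. We stratify the fiber $t=0$ by the orbits of the group attached to the \emph{facet} $\ff$. A torus-fixed point $y$ of this fiber is also a point of the apartment, and so defines a cocharacter $\xi_y$. This cocharacter contracts a neighborhood of $y$, gives $t$ degree $h$, and has stabilizers inside $\mu_2$ away from $y$. We perform the weighted blow-up of each orbit given by $\xi_y$, and then blow up the $\mu_2$-fixed locus. The new components have multiplicities $h$ and $(h+\nu)/2$, where $\nu$ is the order of vanishing of $t$ along the fixed locus at the preceding stage. The key point is that $\nu\leq h$ throughout. The result dominates the local model of $\ff$ because $\xi_y$ acts trivially on the fiber of that model over $y$.

Theorem \ref{thm:main} passes to Shimura varieties by linear modification \cite{P}. Let $\mathscr S_K$ be an integral model over $\CO_E$ with a local model diagram
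\[
\mathscr S_K\longleftarrow\widetilde{\mathscr S}_K\longrightarrow\RM,
\]
in which the left arrow is a $\CG$-torsor and the right arrow is smooth and equivariant. The center in Theorem \ref{thm:main} pulls back to $\widetilde{\mathscr S}_K$ and descends to $\mathscr S_K$. Since blowing up commutes with smooth base change, we get the following.

\begin{cor}
Under \eqref{hyp}, a blow-up of $\mathscr S_K$ centered in the special fiber is regular, and its special fiber has normal crossings with multiplicities at most $h$.
\end{cor}

\begin{example}
Let $\mathscr A_{g,I}$ be the Siegel moduli scheme over $\BZ_p$ of chains of isogenies of type $I$, with small enough level away from $p$, together with its local model diagram \cite{RZ,Go}. For all $g$ and $I$ it has a regular modification over $\BZ_p$ whose special fiber has normal crossings and multiplicities at most two. The case $|I|=1$, $p>2$, is the example given in \cite{YZZ}.
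\end{example}

\section{Local models and their conical charts}\label{sec:charts}

We assume \eqref{hyp}. The local model depends only on the adjoint triple, up to extension of the reflex field \cite[Proposition 1.8]{YZZss}. We therefore replace $G$ by $G_{\rm ad}$, keeping the original $e$ and $E$. Put $R=\CO_{\breve F}$, with residue field $k$, and $\varepsilon=e(E/F)$. Then
\[
\CO_{\breve E}=R[t]/(t^\varepsilon-\pi_0).
\]
Let $B=\Spec R[t]$, mapped to $\Spec\CO[u]$ by $u=t^\varepsilon$. The Frobenius of $\breve E/E$ lifts to an automorphism $\sigma$ of $B$ over $\Spec\CO[u]$, with $\sigma(t)=\pm t$.

\subsection{Auxiliary families}

We recall the constructions of \cite[\S\S 3, 4, 6, 7]{PZ}; see also \cite[\S 2.2]{HPR}. There is a reductive group $\underline G$ over $\CO[u^{\pm1}]$ which specializes to $G$ at $u=\pi_0$. It has smooth affine models $\uG_\ff\to\uG_x$ over $\CO[u]$ with connected fibers. These specialize to the parahoric group schemes of $\ff$ and $x$, both at $u=\pi_0$ and over $\kappa[[u]]$, where $\kappa$ is the fraction field or the residue field of $\CO$. Over $R[u^{\pm1}]$, the group $\underline G$ is the twist of a split group $H$ by a pinned automorphism, along the cover $v^e=u$. Its standard split torus $T_0$ has an apartment containing $\ff$.

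The torus $\bT=T_0\times\Gm$ acts on these group schemes over $R$, by conjugation and by scaling $v$; compare \cite[Lemma 5.4]{Zhu}. We regard characters of $\bT$ as affine functions on the apartment. Then
\[
\Lie\underline G\otimes R=\bigoplus_a\fg_a,\qquad
u\fg_a=\fg_{a+1},\qquad
\Lie\uG_x\otimes R=\bigoplus_{a(x)\geq0}\fg_a,
\]
and similarly for $\ff$. The non-constant weights $a$ are the affine roots. Since $G$ is adjoint, they generate $X^*(\bT)$ together with the constant $1/e$.

Each element of the Iwahori--Weyl group $\widetilde W$ has a representative $g\in\underline G(R[u^{\pm1}])$ normalizing $T_0$. Such a $g$ also normalizes $\bT$. Indeed, $g(v)^{-1}g(\lambda v)$ is an $R[\lambda^{\pm1},v^{\pm1}]$-point of the maximal torus of $H$ that equals $1$ at $\lambda=1$, so it is a cocharacter of $T_0$ in $\lambda$. Frobenius acts on $\underline G\otimes R$ through such an element and a pinned semilinear automorphism, so it normalizes $\bT$ too. It fixes $x$ and $\ff$.

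Let $\Gr_\ff\to\Gr_x$ be the global affine Grassmannians of $\uG_\ff$ and $\uG_x$, pulled back to $B$. They are ind-projective. Their geometric fibers are affine flag varieties over $t=0$, and affine Grassmannians of $H$ elsewhere. Over $B[1/t]$ the two coincide, and $\mu$ defines a closed subscheme $X$ which is a smooth family of flag varieties. Define
\[
Y=\text{closure of $X$ in }\Gr_x,\qquad
W=\text{closure of $X$ in }\Gr_\ff .
\]
These are integral schemes, flat over $R$ and projective over $B$. Put $\bG=\uG_\ff\times_{\CO[u]}B$. The positive loop group of $\uG_\ff$ acts on $X$ through $\bG$, because $\mu$ is minuscule. By flatness the same is true on $Y$ and $W$. So $\bG$, $\bT$ and $\sigma$ act compatibly on $W\to Y$. A subscript $0$ on $Y$ or $\bG$ denotes the fiber over $t=0$.

We use the known comparison between these families and canonical local models:
\begin{equation}\label{eq:comparison}
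\RM\otimes\CO_{\breve E}\ \text{ is the normalization of the closure of $X_{\breve E}$ in }\ \Gr_\ff\times_B\Spec\CO_{\breve E}.
\end{equation}
See \cite[\S 2.2]{KP}, \cite[\S 2]{HPR} and \cite[\S 7]{AGLR}.

\begin{lem}\label{lem:linear}
The schemes $Y$ and $W$ are covered by $\bT$-stable affine open subsets.
\end{lem}

\begin{proof}
Put $\Lambda=\Lie\uG_x\otimes_\CO R[t]$. The adjoint representation attaches a lattice $\Lambda_z$ to each point $z$ of $\Gr_x$. As $\mu$ is minuscule, the closed conditions
\begin{equation}\label{eq:lattice}
(u-t^\varepsilon)\Lambda\subset\Lambda_z\subset(u-t^\varepsilon)^{-1}\Lambda
\end{equation}
hold on $X$, hence on $Y$. We obtain a $\bT$-equivariant map from $Y$ to a Grassmannian of a free $R[t]$-module with a basis of weight vectors.

The map $z\mapsto\Lambda_z$ is injective on the points of each connected component of a geometric fiber of $\Gr_x$. Indeed, by the Bruhat decomposition it suffices to see that an element of the affine Weyl group which fixes $\Lambda$ fixes the corresponding facet. This holds because a facet is determined by the affine roots that are non-negative on it. So the map from $Y$ to the Grassmannian is finite, and we take the preimages of the Pl\"ucker charts. For $W$, use $\Lie\uG_\ff$ instead.
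\end{proof}

\subsection{Charts at the fixed points}

Let $\Sigma$ be the finite set of $\bT$-fixed points of $Y(k)$. Each lies over $t=0$ and is the coset of some $w\in\widetilde W$. It thus extends to a $\bT$-fixed $R$-point $y$ of $\Gr_x$, and we write $y_k$ for the closed point. We also write $y$ for the point $wx$ of the apartment. By \eqref{hyp}, the formula
\begin{equation}\label{eq:xi}
\langle a,\xi_y\rangle=-N\,a(y),\qquad a\in X^*(\bT),
\end{equation}
defines a cocharacter $\xi_y$ of $\bT$. We say that a function $f$ has degree $n$ if $f(\xi_y(\lambda)z)=\lambda^nf(z)$. The torus acts on the points of $B$ through the character $-1/\varepsilon$, so $t$ has degree $h$. Applying \eqref{eq:lattice} at $y_k$ shows that, for every affine root $a$,
\begin{equation}\label{eq:bound}
a(x)\geq0\ \Longrightarrow\ a(y)\geq-1 .
\end{equation}

\begin{lem}\label{lem:cone}
Let $y\in\Sigma$.
\begin{enumerate}
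\item The section $y$ lies in $Y$. It has a $\bT$-stable open neighborhood $U_y=\Spec A$, where $A=\bigoplus_{n\geq0}A_n$, $A_0=R$, and $A_{>0}$ is the ideal of $y$.
\item The action of $\xi_y$ on $W\times_YU_y$ extends to a morphism $\BA^1\times(W\times_YU_y)\to W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Spec A$ be a $\bT$-stable affine neighborhood of $y_k$, and let $\fm$ be the ideal of $y_k$. The tangent space of the affine flag variety at $y_k$ is $\bigoplus_{a(y)<0}\fg_a\otimes k$. It has positive $\xi_y$-weights, as does the tangent line of $B$. Hence every $A/\fm^j$ is generated over $R$ by elements of positive degree. As $A$ is a domain, $\bigcap_j\fm^j=0$. So $A_n=0$ for $n<0$, and $A_0=R$ because $R$ is complete. The resulting fixed section is $y$, since the $\xi_y$-fixed locus of $\Gr_x$ is unramified over $R$ at $y_k$.

(2) The fiber of $\Gr_\ff\to\Gr_x$ over $y_k$ is a flag variety of the reductive quotient of the parahoric at $y$. The roots of that quotient vanish at $y$, so $\xi_y$ acts trivially on the fiber. Thus each closed point of $W$ over $y_k$ is fixed, with non-negative tangent weights. As in (1), any $\bT$-stable affine neighborhood of it has no functions of negative degree, so the action on that neighborhood extends to $\BA^1$. The complement of the union of these neighborhoods has a closed $\bT$-stable image in $Y$ that misses $y_k$. By (1), this image misses $U_y$.
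\end{proof}

Note that $U_y$ is the locus contracted to $y$ by $\xi_y$, so it is unique.

Fix an alcove over $\breve F$ whose closure contains $\ff$, and let $\kappa$ be an algebraically closed field over $R$. We use the Bruhat decomposition of the affine flag variety \cite[\S 8]{PR}. The Iwahori orbit $C_y$ of $y$ over $\kappa$ is $\bT$-equivariantly the product of the lines $\fg_a\otimes\kappa$, for the affine roots $a$ that are positive on the alcove and negative at $y$. It is contracted to $y$ by $\xi_y$, so $C_y\subset U_y$. The cells $C_y$ with $y\in\Sigma$ partition $Y_0(\kappa)$.

Let $O_y\subset Y_0$ be the $\bG_0$-orbit of the section $y$. Its fixed points form one orbit of the Weyl group $W_\ff$ of $\ff$, and its fibers over $R$ have dimension
\[
\ell(y)=\#\{\text{affine roots }a:\ a|_\ff\geq0,\ a(y)<0\}.
\]
If $U_y$ meets $O_{y'}$ over $\kappa$, then $y$ lies in the closure of $O_{y'}$ over $\kappa$. So either $O_{y'}=O_y$ or $\ell(y')>\ell(y)$. It follows that
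\[
Y^{(r)}:=Y\setminus\bigcup_{\ell(y)<r}O_y\ =\ X\cup\bigcup_{\ell(y)\geq r}U_y
\]
is open in $Y$, and that each orbit with $\ell(y)=r$ is closed in $Y^{(r)}$.

Let $\bG_y^+\subset\bG$ be the closed subscheme of points that $\xi_y$ contracts to the identity of $\bG_0$. It is a subgroup scheme over $B$. Since $\bG$ is smooth and affine, $\bG_y^+\simeq V_y\times_RB$, where $V_y$ is an affine space whose weights are the positive $\xi_y$-weights of $\Lie\bG_0$.

\begin{lem}\label{lem:slice}
There is a $\xi_y$-stable closed subscheme $S_y\subset U_y$ for which the action map
\[
V_y\times_RS_y=\bG_y^+\times_BS_y\longrightarrow U_y
\]
is an isomorphism. It identifies $V_y\times S_y^*$ with $U_y\setminus O_y$, where $S_y^*=S_y\setminus y$.
\end{lem}

\begin{proof}
By \eqref{eq:bound}, each root counted by $\ell(y)$ has $a(x)<1$, and so occurs in $\Lie\bG_0$. Hence $V_y$ has dimension $\ell(y)$, and the orbit map $V_y\to Y_0$ at $y$ is injective on the tangent space over $k$. Choose homogeneous $f_1,\dots,f_{\ell(y)}\in A_{>0}$ whose differentials restrict to a basis of the dual of that space. Let $S_y$ be their zero scheme.

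The action map is equivariant and its source is contracted to $(1,y)$, so it lands in $U_y$. Near $(1,y_k)$, the source is isomorphic to the subscheme of $\bG_y^+\times_BY$ defined by $f_i(g^{-1}z)=0$. By the Jacobian criterion, the map is \'etale at that point. It therefore induces an isomorphism of completed local rings. These completions are the products of the graded pieces, so the map is an isomorphism.

Finally, each geometric fiber of $S_y\cap O_y$ is $\xi_y$-stable and of dimension zero. It thus consists of $y$ alone.
\end{proof}

The bound on the multiplicities rests on the next lemma.

\begin{lem}\label{lem:stab}
Let $z$ be a geometric point of $U_y$ that is fixed by $\xi_y(\mu_n)$.
\begin{enumerate}
\item If $z$ lies in the cell $C_{y'}$, then $\xi_y|_{\mu_n}=\xi_{y'}|_{\mu_n}$.
\item If $z$ is not on the section $y$, then $n\leq N$.
\end{enumerate}
In particular, the stabilizers of the $\xi_y$-action on $U_y\setminus y$ are subgroup schemes of $\mu_2$.
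\end{lem}

\begin{proof}
(1) Work over the field $\kappa$ of $z$. The Moy--Prasad lattices $\prod_{Na(x)\geq j}\fg_a\otimes\kappa$, for $j\in\BZ$, are stable under the parahoric of $x$. Their successive quotients define $\bT$-equivariant vector bundles $\mathcal V_j$ on the affine flag variety. The fiber of $\mathcal V_j$ at $y''\in\Sigma$ is $\bigoplus_{Na(y'')=j}\fg_a\otimes\kappa$.

The maps $\lambda\mapsto\xi_y(\lambda)z$ and $\lambda\mapsto\xi_{y'}(\lambda)z$ extend to $\BA^1$. They join $z$ to $y$ and to $y'$ inside the fixed locus of $\xi_y(\mu_n)$. Along them, the fibers of $\mathcal V_j$ are isomorphic representations of the diagonalizable group $\mu_n$. At $y$, only the character $-j$ occurs. So the same is true at $y'$, which means that
\[
\langle a,\xi_y\rangle\equiv-Na(y')=\langle a,\xi_{y'}\rangle\pmod n
\]
for every affine root $a$. The two cocharacters also agree on the constant $1/e$. This proves (1).

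(2) If $t(z)\neq0$, then $n$ divides $h$. Otherwise $z$ lies in some $C_{y'}$. We have $z\neq y'$, because $y$ is the only $\xi_y$-fixed point of $U_y$ over $\kappa$. So $z$ has a non-zero coordinate along a root $a$ with $a(x)\geq0>a(y')$. By (1), $z$ is fixed by $\xi_{y'}(\mu_n)$, so $n$ divides $-Na(y')$. By \eqref{eq:bound}, this integer lies between $1$ and $N$.
\end{proof}

\subsection{The resolution of the family}

Consider an integral $B$-scheme of finite type with compatible actions of $\bG$, $\bT$ and $\sigma$. We call a coherent ideal on it \emph{admissible} if it is stable under these actions and contains a power of $t$. Its blow-up is then also called admissible.

We will use the following criterion. Let $f$ be an equivariant projective morphism of such schemes that is an isomorphism over $t\neq0$. Suppose that $\CO(-D)$ is $f$-ample for some invariant effective Cartier divisor $D$ supported on $t=0$. Then $f$ is the blow-up of the admissible ideal $t^cf_*\CO(-mD)$, for suitable $m,c\gg0$. In particular, a composite of admissible blow-ups is an admissible blow-up.

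\begin{thm}\label{thm:family}
There is an admissible blow-up $Z\to Y$ with the following properties.
\begin{enumerate}
\item[(a)] The scheme $Z$ is smooth over $R$, and $\operatorname{div}(t)=\sum m_iD_i$ has simple normal crossings relative to $R$. Here the $D_i$ are $R$-smooth, $\sigma$-stable and possibly disconnected, and $1\leq m_i\leq h$.
\item[(b)] The morphism $Z\to Y$ lifts to $W$.
\end{enumerate}
\end{thm}

The proof occupies \S\ref{sec:blowups}. We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\RM'\subset Z$ be defined by $t^\varepsilon=\pi_0$. At a closed point of $\RM'$, the local ring of $Z$ has regular parameters $\pi_0,x_1,\dots,x_n$ such that $t$ is a unit times a non-constant monomial in the $x_i$, with exponents at most $h$. The $x_i$ are then regular parameters of $\RM'$. So $\RM'$ is regular and flat over $\CO_{\breve E}$, with generic fiber $X_{\breve E}$. Its special fiber is the simple normal crossings divisor $\sum m_i(D_i\cap\RM')$.

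By (b), $\RM'$ maps to the closure of $X_{\breve E}$ in $\Gr_\ff$. As $\RM'$ is normal, \eqref{eq:comparison} gives a projective morphism $\RM'\to\RM\otimes\CO_{\breve E}$. It is the identity on generic fibers, so it commutes with $\CG$ and $\sigma$. The exceptional Cartier divisor of $Z\to Y$ restricts to an invariant, relatively anti-ample divisor supported in the special fiber. As in the criterion above, $\RM'$ is the blow-up of an ideal that is stable under $\CG$ and $\sigma$ and contains a power of $\pi_0$.

This ideal descends to $\RM$ by Galois descent. Its blow-up $\RM^\reg$ satisfies $\RM^\reg\otimes\CO_{\breve E}=\RM'$, and so is regular. The $\sigma$-stable divisors $D_i\cap\RM'$ descend to regular divisors that meet transversally. Hence the special fiber of $\RM^\reg$ has simple normal crossings, with multiplicities $m_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
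We check \eqref{hyp} with $N=2$, taking for $x$ any vertex of $\ff$. In case (1), the vertices of the fundamental alcove of a simple factor are $0$ and the points $\omega_i^\vee/c_i$. Here the $c_i$ are the coefficients of the highest root, and they are at most $2$. In case (2), $x$ is given by a lattice $L$ with $\pi_0L^\vee\subset L\subset L^\vee$. Over $\breve F$ it is a vertex, or the midpoint of an edge, in the building of $\mathrm{PGL}_n$. In case (3), $x$ is again given by such a lattice, and we have $e\leq2$. The lattice has an orthogonal basis whose norms have valuation $0$ or $1$. Over $\breve F(\sqrt{\pi_0})$, the point $x$ therefore comes from a self-dual lattice, and is hyperspecial. Finally, \eqref{hyp} is preserved by products and unramified Weil restrictions.
\end{proof}

\subsection{Optimality in the Siegel case}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Theorem \ref{thm:main} gives the upper bounds, since we may take $N=1$ when $I$ meets $\{0,g\}$. Now let $I\subset\{1,\dots,g-1\}$, and suppose that $\RM'\to\RM$ is an equivariant resolution with reduced special fiber. We base change to $R$.

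Take a basis with $\langle e_a,e_{2g+1-a}\rangle=1$ for $a\leq g$, all other pairings of $e_a$ with $e_b$, $a\le b$, being zero. Put
\[
\Lambda_i=\langle\pi_0^{-1}e_1,\dots,\pi_0^{-1}e_i,e_{i+1},\dots,e_{2g}\rangle .
\]
By \cite{Go}, $\RM$ is the closure of the Lagrangian Grassmannian in $\prod_{i\in I}\Gr(g,\Lambda_i)$. The components of $\RM_k$ are the closures of the orbits of the coordinate Lagrangians, and they correspond bijectively to the $W_\ff$-orbits of these Lagrangians. By the Iwasawa decomposition, they also correspond bijectively to the $\CG(R)$-orbits in $\RM(R)$.

Each component $D$ of $\RM'_k$ is $\CG$-stable and, by Hensel's lemma, meets some $R$-point $P$. This point meets no other component, because $\RM'$ is regular. The image of $D$ is the component of $\RM_k$ attached to $P$. Hence distinct components of $\RM'_k$ map onto distinct components of $\RM_k$. Consequently, if $z\in\RM(k)$ lies on only one component, then $\RM'$ is smooth above $z$, and $z$ lifts to $\RM(R)$.

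Let $\varpi^2=\pi_0$, and consider the Lagrangian spanned by
\[
e_g+\varpi^{-1}e_1,\qquad e_{g+1}-\varpi e_{2g},\qquad e_{g+2},\dots,e_{2g-1}.
\]
It specializes to the point $z$ with $\mathcal F_j=\langle e_g,\dots,e_{2g-1}\rangle\subset\Lambda_j\otimes k$ for all $j\in I$. Put $i=\min I$. The maps $\mathcal F_i\to\Lambda_j\otimes k$ are injective at $z$. So near $z$, the projection from $\RM$ to the local model of level $\{i\}$ is an open immersion. The latter model has irreducible special fiber, since the Weyl group of $\mathrm{Sp}_{2i}\times\mathrm{Sp}_{2g-2i}$ is transitive on coordinate Lagrangians. Thus $z$ lies on only one component.

However, the image of $\mathcal F_i$ in $\Lambda_i/\Lambda_i^\vee$ has dimension $i-1$ at $z$. It has dimension $i$ for each coordinate Lagrangian, hence for the reduction of each $R$-point. This is a contradiction.
\end{proof}

\section{Weighted blow-ups and the proof of Theorem \ref{thm:family}}\label{sec:blowups}

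\subsection{The weighted centers}

By Lemma \ref{lem:slice}, the graded ring $\CO(S_y)$ is identified with the ring of $\bG_y^+$-invariant functions on $U_y$. Let $I_{y,n}\subset\CO(U_y)$ be the ideal generated by $\CO(S_y)_{\geq n}$. It does not depend on the choice of $S_y$, and it is $\bT$-stable.

\begin{prop}\label{prop:filtration}
Fix $r\geq0$. There are admissible ideals $\CI_n$ on $Y^{(r)}$, for $n\in\BZ$, which are trivial on $Y^{(r+1)}$ and restrict to $I_{y,n}$ on $U_y$ whenever $\ell(y)=r$.
\end{prop}

\begin{proof}
Fix $y$ with $\ell(y)=r$, and drop it from the notation. Let $\Omega\subset\bG\times_BU$ be the open set of pairs $(g,z)$ with $gz\in U$. Let $p_1,p_2\colon\Omega\to U$ be the projection and the action. We claim that $p_2^*I_n=p_1^*I_n$.

First we prove the inclusion $p_2^*I_n\subset p_1^*I_n$ at $(1,y_k)$. Choose homogeneous local coordinates $a_i,b_j$ for $\bG$ over $B$ at the identity of $\bG_0$, vanishing on the identity section, with $\deg a_i>0\geq\deg b_j$. Let $Q$ be the zero scheme of the $a_i$. Multiplication $\bG^+\times_BQ\to\bG$ is \'etale at the identity. So the map
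\[
\bG^+\times_BQ\times_B\bG^+\times_BS\longrightarrow\bG\times_BU,\qquad
(g',q,g'',z)\longmapsto(g'qg''^{-1},g''z),
\]
is \'etale at the base point. Let $f\in\CO(S)_m$ with $m\geq n$. As $f$ is $\bG^+$-invariant, $p_2^*f$ pulls back to $f(qz)$. Expand this function as a power series $\sum_Jf_J(z)\,b^J$. By equivariance, $f_J$ is homogeneous of degree $m-\deg b^J\geq n$. This gives the inclusion in the completed local ring, hence in the local ring.

Next, $\CO_\Omega/p_1^*I_n$ has a finite filtration whose quotients are the restrictions to $\Omega$ of $\CO(S)_j\otimes_R\CO_{\bG_0\times V}$, for $j<n$. Each $\CO(S)_j$ is free over $R$, and $\bG_0\times V$ is integral. So a section of this sheaf that vanishes near $(1,y_k)$ is zero. The inclusion therefore holds on all of $\Omega$. The involution $(g,z)\mapsto(g^{-1},gz)$ gives the opposite inclusion, and the claim follows.

By smooth descent, $I_n$ extends to a $\bG$-stable ideal on the open set $\bG\cdot U$. This ideal is trivial outside $O_y$, which is closed in $Y^{(r)}$. So it extends by the unit ideal to $Y^{(r)}$.

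The other fixed points of $O_y$ are the $wy$ with $w\in W_\ff$. Such a $w$ has a representative in $\bG(B)$ normalizing $\bT$. This representative carries $\xi_y$ to $\xi_{wy}$, and hence $I_{y,n}$ to $I_{wy,n}$. So the extended ideal depends only on the orbit. In the same way, $\sigma$ carries $I_{y,n}$ to $I_{\sigma y,n}$. We take for $\CI_n$ the product of these ideals over the orbits with $\ell(y)=r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

Put $\theta_y=\xi_y|_{\mu_2}$. Suppose that $Z$ satisfies (a), and let $z$ be a geometric point of $Z$ fixed by a homomorphism $\theta\colon\mu_2\to\bT$. The divisors $D_i$ are $\bT$-stable. Define
\[
\nu_\theta(z)=\sum m_i,
\]
where the sum runs over those $i$ for which $\theta$ acts non-trivially on the fiber of $\CO(D_i)$ at $z$. Only divisors through $z$ contribute. The function $\nu_\theta$ is locally constant on the fixed locus $Z^\theta$.

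By descending induction on $r$, we construct an admissible blow-up $Z^{(r)}\to Y^{(r)}$ that satisfies (a), (b) and the following condition.
\begin{enumerate}
\item[(c)] If $\ell(y)\geq r$, then $\nu_{\theta_y}\leq h$ at every $\theta_y$-fixed point of $Z^{(r)}$ over $U_y$.
\end{enumerate}
The case $r=0$ gives the theorem. For large $r$ we have $Y^{(r)}=X$, and we take $Z^{(r)}=X$.

Suppose that $Z=Z^{(r+1)}$ has been constructed, as the blow-up of an admissible ideal $\mathcal J$. In the local computations below, $y$ is a point of $\Sigma$ with $\ell(y)=r$, and we omit the subscript $y$. Put $Z_S=Z\times_YS^*$. By equivariance and Lemma \ref{lem:slice}, the part of $Z$ over $U\setminus O_y$ is $V\times Z_S$. Hence $Z_S$ is smooth over $R$, and the $D_i$ cut out a relative simple normal crossings divisor on it. We have
\begin{equation}\label{eq:key}
\nu_\theta\leq h\quad\text{on }Z_S^\theta .
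\end{equation}
Indeed, $\nu_\theta=0$ where $t\neq0$. A fixed point with $t=0$ lies over a cell $C_{y'}\subset U_{y'}$ with $\ell(y')>r$. Then $\theta=\theta_{y'}$ by Lemma \ref{lem:stab}(1), and (c) applies.

\smallskip\noindent
\emph{The weighted blow-up.}
Consider the graded algebra $\mathcal R=\bigoplus_{n\in\BZ}\CI_ns^{-n}$, in which $s$ has degree $-1$. Put
\[
Y^\sharp=\Spec\mathcal R\setminus V(\mathcal R_{>0}).
\]
The grading gives an auxiliary action of $\Gm$ on $Y^\sharp$. The actions of $\bG$, $\bT$ and $\sigma$ lift to $Y^\sharp$, fixing $s$ and commuting with this $\Gm$. The open set $s\neq0$ is $Y^{(r+1)}\times\Gm$. Since
\[
\bigoplus_n\CO(S)_{\geq n}\,s^{-n}=\Bigl(\bigoplus_m\CO(S)_m\,s^{-m}\Bigr)[s],
\]
we have $Y^\sharp|_U=V\times S^*\times\BA^1$. The map to $U=V\times S$ and the auxiliary action are
\begin{equation}\label{eq:chart}
(v,z,s)\longmapsto(v,\xi(s)z),\qquad
\lambda\cdot(v,z,s)=(v,\xi(\lambda)z,\lambda^{-1}s).
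\end{equation}

Let $Z^\sharp$ be the blow-up of $Y^\sharp$ along the schematic closure of $V(\mathcal J)\times\Gm$. This center is stable under all the actions. On $V\times S^*$, the ideal $\mathcal J$ is pulled back from a $\xi$-stable ideal $\mathcal J_S$ on $S^*$. So over $U$ the center is $V\times V(\mathcal J_S)\times\BA^1$, and
\[
Z^\sharp|_U=V\times Z_S\times\BA^1,\qquad t=s^h\,t(z).
\]
Thus $Z^\sharp$ is smooth over $R$. On it, $\operatorname{div}(t)$ has relative simple normal crossings. It consists of $\{s=0\}$ with multiplicity $h$, and of the closures of the $D_i\times\Gm$ with multiplicities $m_i$.

\smallskip\noindent
\emph{The second blow-up and the quotient.}
By Lemma \ref{lem:stab}, the auxiliary $\Gm$ acts on $Y^\sharp$ with stabilizers inside $\mu_2$. Let $Z^\flat$ be the blow-up of $Z^\sharp$ along the fixed scheme
\[
\Phi=(Z^\sharp)^{\mu_2},\qquad\Phi|_U=V\times Z_S^\theta\times\{0\}.
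\]
We define $Z^{(r)}=Z^\flat/\Gm$.

Let us check that this quotient exists and is an admissible blow-up of $Y^{(r)}$. The quotient $Y'=Y^\sharp/\Gm=\Proj\bigoplus_{n\geq0}\CI_n$ is the blow-up of $\CI_m$ for sufficiently divisible $m$. At each point of $Y^\sharp$, the degrees of the non-vanishing homogeneous functions generate a subgroup of $\BZ$ containing $2$. Hence, locally on $Y'$, there is a unit $f$ of degree $2$ on $Y^\sharp$. Over $U$ we may take $f$ to be pulled back from $S^*$.

The scheme $Z^\flat$ is the blow-up of a $\Gm$-stable admissible ideal $\mathcal K$ on $Y^\sharp$. For a homogeneous local generator $g$ of $\mathcal K$, the chart $D_+(g)$ equals $D_+(g^2f^{-\deg g})$. The rings of invariants of these charts therefore glue to
\[
Z^{(r)}=\Proj_{Y'}\bigoplus_{m\geq0}(\mathcal K^m)^{\Gm}.
\]
This algebra is finitely generated, so $Z^{(r)}$ is an admissible blow-up of $Y'$, and hence of $Y^{(r)}$. Over $Y^{(r+1)}$ it equals $Z$. The unit $f$ also shows that $Z^\flat/\mu_2\to Z^{(r)}$ is a Zariski locally trivial $\Gm$-torsor.

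\smallskip\noindent
\emph{Proof of} (a).
By the last remark, it suffices to treat $Z^\flat/\mu_2$. Away from the exceptional divisor, $\mu_2$ acts freely. There, smoothness and the normal crossings property descend along the flat quotient map, with the same multiplicities.

Near a point $(v,z,0)$ of $\Phi$, choose \'etale coordinates over $R$ consisting of $s$, coordinates on $V$, and coordinates on $Z_S$. We take them to be even or odd for $\mu_2$, and to include equations of the $D_i$ through $z$. This is possible also for $p=2$, since $\mu_2$ is diagonalizable. The odd coordinates $w_1=s,w_2,\dots,w_c$ generate the ideal of $\Phi$. Their exponents in $t$ add up to $h+\nu$, where $\nu=\nu_\theta(z)$.

Consider the chart $\Spec C$ of $Z^\flat$ on which $w_j$ generates this ideal. Its coordinates are $w_j$, the ratios $w_i/w_j$ for $i\neq j$, and the old even coordinates. Only $w_j$ is odd, and every odd function is $w_j$ times an even one. Thus
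\[
C=C^{\mu_2}\oplus w_jC^{\mu_2},\qquad C^{\mu_2}/(w_j^2)=C/(w_j).
\]
It follows that $\Spec C^{\mu_2}$ is smooth over $R$ along $w_j^2=0$, with $w_j^2$ replacing $w_j$ as a coordinate. In these coordinates,
\[
t=(\text{unit})\cdot(w_j^2)^{(h+\nu)/2}\cdot(\text{a monomial in the other coordinates}),
\]
and the exponents of the last monomial are among $h$ and the $m_i$. The number $(h+\nu)/2$ is an integer because $t$ is even. By \eqref{eq:key}, it is at most $h$.

As the new list of divisors we take the closures of the $D_i$, the image $D_{\rm new}$ of the strict transform of $\{s=0\}$, and the image of the exceptional divisor. The last of these is split into parts according to multiplicity. All these divisors are smooth and $\sigma$-stable. This proves (a).

\smallskip\noindent
\emph{Proof of} (b).
Let $\varphi\colon Z\to W$ be the given lift. On $Z^\sharp|_U$, consider
\[
(v,z,s)\longmapsto\bigl(v,s^ht(z)\bigr)\cdot\bigl(\xi(s)\varphi(z)\bigr),
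\]
where the first factor is a point of $V\times B=\bG^+$. By Lemma \ref{lem:cone}(2), this is a morphism to $W$, including along $s=0$. By \eqref{eq:chart}, it lifts the map to $Y$. Lifts are unique, because $W\to Y$ is separated and is an isomorphism over $t\neq0$. So these local lifts glue with $\varphi$ to a $\Gm$-invariant morphism $Z^\sharp\to W$. Its composite with $Z^\flat\to Z^\sharp$ factors through the quotient $Z^{(r)}$.

\smallskip\noindent
\emph{Proof of} (c).
Nothing has changed over $Y^{(r+1)}$, so we need only treat $y$ with $\ell(y)=r$. We have $Z^{(r)}|_U=V\times Z_S'$, where $Z_S'$ is the quotient by $\Gm$ of the blow-up of $Z_S\times\BA^1$ along $Z_S^\theta\times\{0\}$. It suffices to bound $\nu_\theta$ on $Z_S'$.

The element $\xi(\lambda)$ of $\bT$ acts by $(z,s)\mapsto(\xi(\lambda)z,s)$. By \eqref{eq:chart}, this agrees with $(z,s)\mapsto(z,\lambda s)$ modulo the auxiliary action. So on $Z_S'$, the action of $\theta$ is induced by the $\mu_2$-action that scales $s$ and fixes $Z_S$. Let $z'$ be a fixed point of $Z_S'$. There are three cases.

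If $z'$ lies over $S^*$, then \eqref{eq:key} applies.

Suppose that $z'$ lies on $D_{\rm new}$. This divisor of $Z_S'$ is pointwise fixed. So $\nu_\theta(z')$ may be computed at a generic point of it. No other component passes through that point, and thus $\nu_\theta(z')\leq h$.

In the remaining case, $z'$ lies on the exceptional divisor but not on $D_{\rm new}$. The unit $f$ is invariant under scaling $s$, so $z'$ lifts to a fixed point of the corresponding $\Gm$-torsor. This lift lies in the chart with $w_j=s$, over some $z\in Z_S^\theta$. The coordinates there are $s^2$, the ratios $w_i/s$ for $i\geq2$, and the old even coordinates. Scaling $s$ by $\mu_2$ acts non-trivially exactly on the ratios $w_i/s$. Hence only those $D_i$ that contribute to $\nu_\theta(z)$ can contribute to $\nu_\theta(z')$. So $\nu_\theta(z')\leq\nu_\theta(z)\leq h$.

This completes the induction, and the proof of Theorem \ref{thm:family}.\qed

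\begin{remark}
Take $G=\GL_n$ at Iwahori level, with $x$ hyperspecial. Then all weights equal one, and $\Phi$ is empty. The construction blows up the Schubert varieties of the special fiber of a Grassmannian, as Genestier proposed. Gora \cite{Gora} reports that for $\Gr(2,5)$ this proposal does not dominate the local model. The sequence as defined in his introduction stops before the Schubert divisor, whereas ours includes it. In this case the homogeneity behind (b) can be seen directly. On $U_y$, the rational map to the Grassmannian of another lattice of the chain is resolved by the maximal minors of a matrix $(t\cdot\mathrm{Id}\mid P)$, where the entries of $P$ are coordinates on $U_y$. These minors all have the same degree.
\end{remark}

\begin{thebibliography}{YZZss}

\bibitem[AGLR]{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c co and T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

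\bibitem[Fa1]{Fa1} G. Faltings, \emph{Explicit resolution of local singularities of moduli-spaces}, J. Reine Angew. Math. \textbf{483} (1997).

\bibitem[Fa2]{Fa2} G. Faltings, \emph{Toroidal resolutions for some matrix singularities}, in: Moduli of abelian varieties, Progr. Math. \textbf{195}, Birkh\"auser, 2001.

\bibitem[Ge]{Ge} A. Genestier, \emph{Un mod\`ele semi-stable de la vari\'et\'e de Siegel de genre $3$ avec structures de niveau de type $\Gamma_0(p)$}, Compositio Math. \textbf{123} (2000).

\bibitem[Gora]{Gora} F. Gora, \emph{Local models, Mustafin varieties and semi-stable resolutions}, arXiv:1912.12492.

\bibitem[G\"o]{Go} U. G\"ortz, \emph{On the flatness of local models for the symplectic group}, Adv. Math. \textbf{176} (2003).

\bibitem[HPR]{HPR} X. He, G. Pappas and M. Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. \textbf{7} (2020).

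\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Schubert varieties and Poincar\'e duality}, Proc. Sympos. Pure Math. \textbf{36} (1980).

\bibitem[KP]{KP} M. Kisin and G. Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[Kn]{Kn} A. Knutson, \emph{Stable map quotients (and orbifold log resolutions) of Richardson varieties}, arXiv:2505.09905.

\bibitem[MP]{MP} R. MacPherson and C. Procesi, \emph{Making conical compactifications wonderful}, Selecta Math. \textbf{4} (1998).

\bibitem[P]{P} G. Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. \textbf{9} (2000).

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. \textbf{219} (2008).

\bibitem[PRS]{PRS} G. Pappas, M. Rapoport and B. Smithling, \emph{Local models of Shimura varieties, I. Geometry and combinatorics}, Handbook of Moduli, vol. III, 2013.

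\bibitem[PaZa]{PaZa} G. Pappas and I. Zachos, \emph{Regular integral models for Shimura varieties of orthogonal type}, Compos. Math. \textbf{158} (2022).

\bibitem[PZ]{PZ} G. Pappas and X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. \textbf{194} (2013).

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. \textbf{141}, 1996.

\bibitem[W]{W} J. W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

\bibitem[YZZ]{YZZ} J. Yang, I. Zachos and Z. Zhao, \emph{Regular integral models of Shimura varieties and a conjecture of Pappas}, arXiv:2610.09475.

\bibitem[YZZss]{YZZss} J. Yang, I. Zachos and Z. Zhao, \emph{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.

\bibitem[Zhu]{Zhu} X. Zhu, \emph{On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. \textbf{180} (2014).

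\end{thebibliography}

\end{document}
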